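# Sharp weak-type gradient estimates for positive measure data, and Boole's inequality in $\mathbb R^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, among all positive measures of given mass in $\mathbb R^n$, a point mass maximizes the volume of every superlevel set of the Newtonian force. The same is true for the gradients of entire $p$-superharmonic functions, which gives the best constant in the classical weak-type gradient estimate for positive data. We also show that a point mass is extremal for the $s$-Riesz transform exactly when $s\le n-1$. In particular, for a polynomial $P$ of degree $N$ the set where $|P'/P|>t$ has area at most $\pi N^2/t^2$.

## 1. Introduction

This paper deals with the size of the region where the field generated by a distribution of positive masses is strong. For a finite positive Borel measure $\mu$ on $\mathbb R^n$, $n\ge2$, with total mass $M$, and for $0<s<n$, the field in question is the *$s$-Riesz transform*

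$$R^s\mu(x)=\int\frac{x-y}{|x-y|^{s+1}}\,d\mu(y),\tag{1}$$

which converges absolutely almost everywhere. When $s=n-1$ this is, up to sign, the Newtonian force. If moreover $n=2$ and $\mu$ counts the zeros of a polynomial $P$, then $|R^1\mu|=|P'/P|$. Throughout, $\beta_n$ is the volume of the unit ball and $\omega_{n-1}=n\beta_n$.

On the real line there is an exact formula, found by Boole [B] in 1857 and used by Loomis [L] in his treatment of the Hilbert transform. If $m_1,\dots,m_J>0$ and $a_j\in\mathbb R$, then

$$\Big|\Big\{x\in\mathbb R:\ \Big|\sum_j\frac{m_j}{x-a_j}\Big|>t\Big\}\Big|=\frac2t\sum_jm_j.\tag{2}$$

In higher dimensions the usual substitute for (2) is the endpoint Hardy–Littlewood–Sobolev inequality

$$|\{|R^s\mu|>t\}|\le K\,\beta_n\Big(\frac Mt\Big)^{n/s},\qquad t>0,\tag{3}$$

normalized here so that a point mass gives $K=1$. The study of these level sets for $P'/P$ goes back to Macintyre and Fuchs [MF]. Their Hausdorff content was estimated sharply, up to unspecified constants, by Anderson and Eiderman [AE] in the plane, and by Eiderman, Nazarov and Volberg [ENV] for all $n$ and $s$.

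Recently Tang and Wang [TW] found the best constant in (3) for the scalar kernel $|x-y|^{-s}$. Their theorem implies (3) with $K=1$ when $s\le n-2$, and with

$$K=\Big[\Gamma\Big(\frac{n-s}2\Big)\,\Gamma\Big(\frac{s+2}2\Big)\Big/\Gamma\Big(\frac n2\Big)\Big]^{n/s}>1$$

when $n-2<s<n$. For the Newtonian force this constant is $\pi^2/4$ in the plane, and it grows like $\sqrt n$. Since it is optimal for the scalar kernel, any improvement has to use the cancellation in (1).

The problem has a well known nonlinear version. Let $1<p<n$, and let $u$ be a $p$-superharmonic solution of

$$-\Delta_pu=\mu\quad\text{in }\mathbb R^n,\qquad \inf u=0.\tag{4}$$

Denote by $u_0$ the radial solution with datum $M\delta_0$, and by $f^*$ the decreasing rearrangement of $f$. For the solution itself, Talenti's method [T1], [T2] gives the optimal bound

$$u^*\le u_0^*\tag{5}$$

(see [AF] and [FM] for $p=2$ on bounded domains). For the gradient, the basic estimate of the theory of measure data is

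$$|\{|\nabla u|>t\}|\le K\,|\{|\nabla u_0|>t\}|,\qquad t>0.\tag{6}$$

We refer to [BBG] for (6), to [AFT] for an approach by rearrangements, and to [DHM] for the borderline case $p=n$. The standard proof bounds the left side of (6) by $|\{u>k\}|+kMt^{-p}$. Even with (5) and the best choice of $k$, this only gives $K=p(n-1)/(n-p)$.

We are thus led to the following question: *is a point mass extremal in (3) and (6), that is, can one take $K=1$?* To our knowledge this has not been answered for the Newtonian force in any dimension, not even for polynomials in the plane.

Our first theorem settles the question for (6), by way of a monotonicity formula. If $1<p<\infty$ and $u$ is a $p$-superharmonic function in $\mathbb R^n$ whose negative part grows sublinearly, then

$$t\longmapsto t^{\frac{n(p-1)}{n-1}}\,|\{|\nabla u|>t\}|\quad\text{is nonincreasing.}\tag{7}$$

From (7) and (5) we deduce that the solutions of (4) satisfy $|\nabla u|^*\le|\nabla u_0|^*$, or explicitly

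$$|\nabla u|^*(\sigma)\le\Big(\frac{M}{n\beta_n^{1/n}\,\sigma^{1-1/n}}\Big)^{\frac1{p-1}},\qquad\sigma>0.\tag{8}$$

We also determine the cases of equality in (6). The same bound holds for a maximal difference quotient of $u$, and this yields a sharp Lipschitz approximation theorem.

To prove (7) we slide cones under the graph of $u$, and we apply the area formula to the map which sends a contact point, and its distance from the vertex, to the vertex and the slope of the cone. Sliding test functions is a classical device for nondivergence equations; see [C], [Sa], and [IS], where cusps are used. The idea of following the measure of the contact set continuously in the opening was used for paraboloids by Nascimento and Teixeira [NT], building on Mooney [M], to find sharp exponents of Hessian integrability. With cones, the integration along generators is the one found in the Heintze–Karcher inequality [HK], and it involves no loss for the fundamental solution.

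Our second theorem deals with (3). If $0<s\le n-1$, and $m_j$ are the masses of the atoms of $\mu$, then

$$\beta_n\sum_j\Big(\frac{m_j}t\Big)^{n/s}\le|\{|R^s\mu|>t\}|\le\beta_n\Big(\frac Mt\Big)^{n/s},\qquad t>0.\tag{9}$$

For a finite sum of point masses and $n=s=1$ the two extreme members of (9) coincide, so (9) is a natural extension of (2). The range of $s$ is exact: for $n-1<s<n$ the upper bound fails for every finite sum of two or more point masses. The link with (7) is the superposition principle of Crandall and Zhang [CZ] and Lindqvist and Manfredi [LM], by which Riesz potentials of order at least 2 are $p$-superharmonic for a suitable $p\ge2$.

For signed measures we obtain (3) with $K=2$ when $s\le n-1$. We do not claim that this last constant is optimal.

## 2. Sharp gradient inequalities for $p$-superharmonic functions

Let $n\ge2$ and $1<p<\infty$, and put

$$s=\frac{n-1}{p-1},\qquad\gamma=\frac ns,\qquad\Phi(r)=\begin{cases}\dfrac{r^{1-s}}{s-1}&\text{if }s\ne1,\\[2mm]-\log r&\text{if }s=1.\end{cases}$$

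We write $\Phi(x)$ for $\Phi(|x|)$. Then $|\nabla\Phi|=|x|^{-s}$ and $-\Delta_p\Phi=\omega_{n-1}\delta_0$. Note that $p<n$ if and only if $s>1$.

We need some standard properties of a $p$-superharmonic function $u:\mathbb R^n\to(-\infty,\infty]$, for which see [HKM, Ch. 7 and 21].

* The function $u$ is lower semicontinuous, finite a.e., and determined by its values a.e.
* Each truncation $\min\{u,k\}$ is a weak supersolution in $W^{1,p}_{\rm loc}$, and one sets $\nabla u=\nabla\min\{u,k\}$ on $\{u<k\}$. In particular $u$ is approximately differentiable a.e., with approximate gradient $\nabla u$ (see [EG, Ch. 6]).
* One has $|\nabla u|^{p-1}\in L^1_{\rm loc}$, and $-\Delta_pu$ is a positive Radon measure, the Riesz measure of $u$.
* The minimum of two $p$-superharmonic functions is $p$-superharmonic. So is an increasing limit of such functions, unless it is identically $+\infty$.

Moreover, by [JLM], $u$ is a viscosity supersolution. This means that if $\varphi$ is $C^2$ near $x$, if $u-\varphi$ has a local minimum at $x$, and if $\nabla\varphi(x)\neq0$, then

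$$\Delta\varphi(x)+(p-2)\,D^2\varphi(x)e\cdot e\le0,\qquad e=\frac{\nabla\varphi(x)}{|\nabla\varphi(x)|}.\tag{10}$$

Define the maximal descending slope

$$Su(x)=\sup\Big\{\frac{(u(x)-u(z))^+}{|x-z|}:\ z\ne x,\ u(z)<\infty\Big\}$$

and the distribution functions

$$A_u(t)=|\{|\nabla u|>t\}|,\qquad V_u(t)=|\{Su>t\}|.$$

At points of approximate differentiability $|\nabla u|\le Su$, so $A_u\le V_u$. We will use the growth condition

$$\liminf_{|x|\to\infty}\frac{u(x)}{|x|}\ge0.\tag{11}$$

**Theorem 1.** *Let $u$ be $p$-superharmonic in $\mathbb R^n$.*

*a) If (11) holds, then the functions $t^\gamma A_u(t)$ and $t^\gamma V_u(t)$, with values in $[0,\infty]$, are nonincreasing on $(0,\infty)$, and they have the same limit as $t\to0$.*

*b) Let $p<n$ and $\inf u=0$, and let the Riesz measure of $u$ have total mass $M=\omega_{n-1}m^{p-1}$, with $0<m<\infty$. Then*

$$A_u(t)\le V_u(t)\le\beta_n\Big(\frac mt\Big)^\gamma,\qquad t>0.\tag{12}$$

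*c) In the setting of b), fix $t>0$ and let $R=(m/t)^{1/s}$. Then $A_u(t)=\beta_nR^n$ if and only if there is $x_0$ such that $u(x)=m\Phi(x-x_0)$ for $|x-x_0|>R$ and $|\nabla u|>t$ a.e. in $B(x_0,R)$.*

*d) If $p\ge n$ and $\limsup_{|x|\to\infty}u(x)/\Phi(x)\le m$ for some $m\in[0,\infty)$, then (12) holds.*

*In b) and d), equality holds in (12) for all $t$ when $u=m\Phi$.*

**Remark.** Part b) is (6) with $K=1$, and it gives (8). When $p=n=2$, part d) applies to every function of the form $u(x)=\int\log\frac{1+|y|}{|x-y|}\,d\mu(y)$ with $\mu$ finite and positive, and one can take $m=\mu(\mathbb R^2)$.

The bound for $V_u$ can be restated as follows.

**Corollary 1.** *Under the hypotheses of b) or d), for each $t>0$ there is a $t$-Lipschitz $p$-superharmonic function $u^t\le u$ with*

$$|\{u\ne u^t\}|\le\beta_n(m/t)^\gamma.$$

*When $u=m\Phi$, no $t$-Lipschitz function differs from $u$ on a set of smaller measure.*

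The main step in the proof of Theorem 1 is the next estimate.

**Lemma 1.** *If $u$ is $p$-superharmonic in $\mathbb R^n$ and satisfies (11), then for $0<a<b<\infty$*

$$\int_a^bV_u(\tau)\,d\tau\le\frac b\gamma\,\big|\{x:\ a<|\nabla u(x)|=Su(x)\le b\}\big|.\tag{13}$$

**Proof.** It is enough to prove (13) with the set

$$E=\{x:\ a\le|\nabla u(x)|=Su(x)\le b\}$$

on the right, since we can then replace $a$ by $a'$ and let $a'\downarrow a$.

The condition $Su(y)>\tau$ means that $u(z)+\tau|z-y|<u(y)$ for some $z$. By lower semicontinuity, it defines an open set $W$ of points $(y,\tau)\in\mathbb R^n\times(0,\infty)$. By Fubini's theorem and inner regularity, we need only show that

$$|F|\le\frac b\gamma\,|E|\tag{14}$$

for every nonempty compact set $F\subset W\cap(\mathbb R^n\times[a,b])$.

*Step 1: contact sets.* For $0<\epsilon\le1$ let

$$u_\epsilon(x)=\inf_z\Big\{u(z)+\frac{|x-z|^2}{2\epsilon}\Big\},$$

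and in this proof let $u_0=u$. By (11) and lower semicontinuity, $u_\epsilon(x)\ge-C-\frac a2|x|$ for $0\le\epsilon\le1$, with $C$ independent of $\epsilon$. Also $u_\epsilon\uparrow u$ as $\epsilon\downarrow0$. Set

$$Z_\epsilon=\big\{(x,y,\tau):\ (y,\tau)\in F,\ \ x\text{ minimizes }z\mapsto u_\epsilon(z)+\tau|z-y|\text{ on }\mathbb R^n\big\},$$

and let $\Gamma_\epsilon$ be the projection of $Z_\epsilon$ on the first variable. Since $\tau\ge a$, a minimizer exists for each $(y,\tau)\in F$. The sets $Z_\epsilon$ are compact and bounded uniformly in $\epsilon$.

Let $(x,y,\tau)\in Z_0$. Then $x\ne y$, because $(y,\tau)\in W$. For all $z$,

$$u(z)\ge u(x)+\tau|x-y|-\tau|z-y|\ge u(x)-\tau|z-x|,$$

so $Su(x)\le\tau$. The middle expression is smooth near $z=x$ and touches $u$ from below there. Hence $|\nabla u(x)|=\tau$ whenever $u$ is approximately differentiable at $x$, and then $Su(x)=\tau$ as well. Therefore

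$$|\Gamma_0|\le|E|.\tag{15}$$

Suppose next that $\epsilon_j\to0$ and that $(x_j,y_j,\tau_j)\in Z_{\epsilon_j}$ converges to $(x,y,\tau)$. For $\epsilon>0$ the functions $u_\epsilon$ are continuous, and they increase to $u$, so $u(x)\le\liminf_j u_{\epsilon_j}(x_j)$. On the other hand, for every $z$,

$$u_{\epsilon_j}(x_j)+\tau_j|x_j-y_j|\le u(z)+\tau_j|z-y_j|.$$

Hence $(x,y,\tau)\in Z_0$. Given an open set $O\supset\Gamma_0$, we can thus find $\epsilon>0$ and $r_0>0$ such that

$$\Gamma_\epsilon\subset O,\qquad|x-y|\ge r_0\ \text{ on }Z_\epsilon.$$

We will show that $|F|\le\frac b\gamma|\Gamma_\epsilon|$. Together with (15) and outer regularity, this gives (14).

*Step 2: the vertex map.* Write $v=u_\epsilon$ and $\Gamma=\Gamma_\epsilon$. The function $v-|x|^2/(2\epsilon)$ is concave. Moreover $v$ is a viscosity supersolution in the sense of (10). Indeed, suppose that $v-\varphi$ has a local minimum at $x$, and let $z_0$ attain the infimum defining $v(x)$. Then $\zeta\mapsto u(z_0+\zeta)-\varphi(x+\zeta)$ has a local minimum at $0$.

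For $(x,y,\tau)\in Z_\epsilon$ put $r=|y-x|$ and $e=(y-x)/r$. Using $|z-y|\le(|z-y|^2+r^2)/(2r)$ we get, for all $z$,

$$v(z)\ge v(x)+\tau r-\tau|z-y|\ge v(x)+\tau e\cdot(z-x)-\frac b{2r_0}|z-x|^2.\tag{16}$$

Combined with semiconcavity, this shows that $v$ is differentiable at $x$, that $\nabla v(x)=\tau e$, and that

$$|v(z)-v(x)-\nabla v(x)\cdot(z-x)|\le C|z-x|^2,\qquad x\in\Gamma,\ z\in\mathbb R^n.$$

Comparing these expansions at two points $x,x'\in\Gamma$, for $|z-x'|=|x-x'|$, we see that $\nabla v$ is Lipschitz on $\Gamma$.

Extend $\nabla v|_\Gamma$ to a Lipschitz map $g$ on $\mathbb R^n$. We have $a\le|g|\le b$ on $\Gamma$, so

$$\Psi(x,r)=\Big(x+r\frac{g(x)}{|g(x)|},\ |g(x)|\Big)$$

is Lipschitz near the compact set

$$\Sigma=\{(x,|y-x|):\ (x,y,\tau)\in Z_\epsilon\}.$$

By construction $\Psi(\Sigma)=F$. The area formula gives

$$|F|\le\int_\Gamma\int_{\{r:\,(x,r)\in\Sigma\}}|\det D\Psi(x,r)|\,dr\,dx.\tag{17}$$

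*Step 3: the Jacobian.* By Alexandrov's theorem, in the form given in [V, Thm. 14.25], at a.e. $x$ the function $v$ has a second order Taylor expansion with a symmetric matrix $H$, and $H$ is also the differential of $\nabla v$ at $x$. At a.e. $x\in\Gamma$ the map $g$ is differentiable and $\Gamma$ has density one, so $Dg(x)=H$.

Fix such a point $x$, and let $\tau=|g(x)|$ and $e=g(x)/\tau$. In an orthonormal basis whose last vector is $e$, write

$$H=\begin{pmatrix}H'&\xi\\ \xi^T&h\end{pmatrix},\qquad\kappa=-\frac{\operatorname{tr}H'}{(n-1)\tau},$$

where $H'$ has size $n-1$. Apply (10) to the Taylor polynomial of $v$ minus $\delta|z-x|^2$, and let $\delta\to0$. We obtain $\operatorname{tr}H'+(p-1)h\le0$, that is,

$$h\le s\tau\kappa.\tag{18}$$

If $(x,r)\in\Sigma$, the first inequality in (16) implies

$$N:=\begin{pmatrix}\frac\tau rI+H'&\xi\\ \xi^T&h\end{pmatrix}\ge0.$$

In particular $h\ge0$, so $\kappa\ge0$ by (18). Taking the trace of the upper left block gives $r\kappa\le1$. Differentiating $\Psi$ we find

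$$D\Psi(x,r)=\begin{pmatrix}I+\frac r\tau H'&\frac r\tau\xi&0\\0&1&1\\ \xi^T&h&0\end{pmatrix},\qquad|\det D\Psi(x,r)|=\Big(\frac r\tau\Big)^{n-1}\det N.$$

Since $N\ge0$, its determinant is at most the product of the determinants of its diagonal blocks. The arithmetic–geometric mean inequality then gives

$$|\det D\Psi(x,r)|\le h\det\Big(I+\frac r\tau H'\Big)\le h\,(1-r\kappa)^{n-1}.$$

If $\kappa=0$, then $h=0$ and the inner integral in (17) vanishes. If $\kappa>0$, then by (18) it is at most

$$h\int_0^{1/\kappa}(1-r\kappa)^{n-1}dr=\frac h{n\kappa}\le\frac{s\tau}n\le\frac b\gamma.$$

Thus $|F|\le\frac b\gamma|\Gamma|$, as required. ///

We also need the usual energy estimate for truncations. We include a proof, since in the whole space a term at infinity has to be discarded.

**Lemma 2.** *Under the hypotheses of Theorem 1 b), for every $k>0$ the set $\{u>k\}$ has finite measure, and*

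$$\int_{\{u<k\}}|\nabla u|^p\,dx\le kM.\tag{19}$$

**Proof.** Let $\mu$ be the Riesz measure of $u$. By the strong minimum principle $u>0$. By the estimate of Kilpeläinen and Malý [KM],

$$u(x)\le C\int_0^\infty\big(r^{p-n}\mu(B(x,r))\big)^{\frac1{p-1}}\frac{dr}r.$$

We have $\mu(B(x,r))\le\min\{M,\beta_nr^n\mathcal M\mu(x)\}$, where $\mathcal M$ is the Hardy–Littlewood maximal operator. Therefore $u\le C(\mathcal M\mu)^{1/q}$, with $q=n(p-1)/(n-p)$ and $C=C(n,p,M)$. It follows that

$$|\{u>k\}|\le Ck^{-q},\qquad k>0.\tag{20}$$

Fix $0<\epsilon<k$ and let $\theta=(\min\{u,k\}-\epsilon)^+$. Take a smooth $\eta$ supported in $B_{2L}$, with $0\le\eta\le1$, $\eta=1$ on $B_L$, and $|\nabla\eta|\le2/L$. We test the supersolution $\min\{u,k\}$ with the nonnegative function $(k-\epsilon-\theta)\eta$, which vanishes on $\{u\ge k\}$. This gives

$$\begin{aligned}\int_{\{\epsilon<u<k\}}|\nabla u|^p\eta&\le\int(k-\epsilon-\theta)|\nabla u|^{p-2}\nabla u\cdot\nabla\eta\\&\le(k-\epsilon)\int\eta\,d\mu+\frac{2k}L\int_{B_{2L}\cap\{u>\epsilon\}}|\nabla u|^{p-1}.\end{aligned}\tag{21}$$

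Choose $0<\delta<\min\{p-1,\,p/(n-p)\}$. The Caccioppoli inequality for positive supersolutions [HKM, Lemma 3.57], applied to the truncations of $u$, and (20) yield

$$\int_{B_{2L}}|\nabla u|^pu^{-1-\delta}\le CL^{-p}\int_{B_{4L}}u^{p-1-\delta}\le CL^{\delta\frac{n-p}{p-1}}.$$

Since $(1+\delta)(p-1)<q$, (20) also shows that $\int_{\{u>\epsilon\}}u^{(1+\delta)(p-1)}<\infty$. By Hölder's inequality, the last term in (21) is then $O(L^{-1+\delta(n-p)/p})$, which tends to $0$ as $L\to\infty$. Letting $L\to\infty$ and then $\epsilon\to0$ we obtain (19). ///

**Proof of Theorem 1.** a) Let $G$ be either $A_u$ or $V_u$. Let $a<b$, and assume $G(a)<\infty$, since otherwise there is nothing to prove. By (13),

$$(b-a)\,G(b)\le(b-a)\,V_u(b)\le\frac b\gamma\big(G(a)-G(b)\big).\tag{22}$$

Hence $\big(1+\gamma(1-a/b)\big)G(b)\le G(a)$. Apply this on each interval of the geometric subdivision of $[a,b]$ into $j$ parts. The result is

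$$\Big(1+\gamma\big(1-(a/b)^{1/j}\big)\Big)^jG(b)\le G(a),$$

and letting $j\to\infty$ gives $b^\gamma G(b)\le a^\gamma G(a)$.

Let $\ell_A\le\ell_V$ be the limits at $0$ of $t^\gamma A_u(t)$ and $t^\gamma V_u(t)$, and suppose $\ell_A<\infty$. In (22) take $G=A_u$ and $a=b/\lambda$ with $\lambda>1$, multiply by $b^{\gamma-1}$, and let $b\to0$. We find

$$\Big(1-\frac1\lambda\Big)\ell_V\le\frac{\lambda^\gamma-1}\gamma\,\ell_A.$$

Letting $\lambda\downarrow1$ gives $\ell_V\le\ell_A$.

b) Condition (11) holds, so by a) it is enough to bound $A_u$. Suppose that

$$A_u(t_0)\ge\beta_n(m_0/t_0)^\gamma$$

for some $t_0,m_0>0$. We must show that $m_0\le m$. Put

$$R=(m_0/t_0)^{1/s},\qquad k=m\Phi(R),\qquad w=\min\{u,k\},$$

and define $\rho\ge0$ by $|\{u\ge k\}|=\beta_n\rho^n$.

We first prove that $\rho\le R$, which is the content of (5). We may assume $\rho>0$. The Schwarz symmetrization $w^\sharp$ equals $k$ on $B_\rho$ and tends to $0$ at infinity. By (19), the Pólya–Szegő inequality, and Hölder's inequality along rays,

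$$\omega_{n-1}m^{p-1}k\ge\int|\nabla w|^p\ge\int|\nabla w^\sharp|^p\ge\omega_{n-1}k^p\Big(\int_\rho^\infty r^{-s}dr\Big)^{1-p}=\omega_{n-1}k^p\,\Phi(\rho)^{1-p}.\tag{23}$$

Thus $k\le m\Phi(\rho)$, that is, $\rho\le R$.

By a), we have $A_u(t)\ge\beta_n(m_0/t)^\gamma$ for all $t\le t_0$. Using (19) once more,

$$\begin{aligned}\omega_{n-1}m^p\,\Phi(R)=kM&\ge\int_{\{u<k\}}|\nabla u|^p\\&\ge\int_0^{t_0}pt^{p-1}\big(A_u(t)-\beta_n\rho^n\big)\,dt\\&\ge\beta_n\int_0^{t_0}pt^{p-1}\big((m_0/t)^\gamma-R^n\big)\,dt\\&=\int_{|x|>R}|\nabla(m_0\Phi)|^p\,dx=\omega_{n-1}m_0^p\,\Phi(R).\end{aligned}\tag{24}$$

In the last step we used $n-1-sp=-s$. Hence $m_0\le m$.

c) The condition is clearly sufficient. Conversely, if $A_u(t_0)=\beta_n(m/t_0)^\gamma$, we can take $m_0=m$ in the argument above. Then equality holds throughout (24), so $\rho=R$. Consequently equality holds throughout (23).

Equality in Hölder's inequality gives $w^\sharp=\min\{m\Phi,k\}$, whose gradient does not vanish on $\{0<w^\sharp<k\}$. The theorem of Brothers and Ziemer [BZ] (see also [BF]) states that for such a profile, equality in the Pólya–Szegő inequality forces $w$ to be a translate of $w^\sharp$. So

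$$\min\{u,k\}=\min\{m\Phi(\cdot-x_0),k\}$$

almost everywhere, and hence everywhere. It follows that $u=m\Phi(\cdot-x_0)$ and $|\nabla u|<t_0$ for $|x-x_0|>R$. Since $A_u(t_0)=\beta_nR^n$, we must have $|\nabla u|>t_0$ a.e. in $B(x_0,R)$.

d) Now $\Phi\to-\infty$ sublinearly at infinity, so (11) holds, and again it is enough to bound $A_u$. For $m'>m$ and $j\in\mathbb N$, the function

$$v_j=\min\{u,\ m'\Phi+j\}$$

is $p$-superharmonic, and it coincides with $m'\Phi+j$ outside a compact set. Hence $t^\gamma A_{v_j}(t)\to\beta_n(m')^\gamma$ as $t\to0$. By a),

$$A_{v_j}(t)\le\beta_n(m'/t)^\gamma\qquad\text{for all }t>0.$$

We have $\nabla v_j=\nabla u$ a.e. on $\{u<m'\Phi+j\}$, and these sets increase to a set of full measure. So $A_u$ satisfies the same bound, and we let $m'\downarrow m$.

Finally, $A_{m\Phi}(t)=\beta_n(m/t)^\gamma$, which proves the last assertion. ///

**Proof of Corollary 1.** Let $u^t(x)=\inf_\zeta\{u(x+\zeta)+t|\zeta|\}$. By (11) this function is finite, and it is $t$-Lipschitz. Being a continuous infimum of $p$-superharmonic functions, it is $p$-superharmonic [HKM, Ch. 7]. Since $\{u\ne u^t\}=\{Su>t\}$, the estimate follows from (12).

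If $v$ is $t$-Lipschitz, then $|\nabla u|=|\nabla v|\le t$ a.e. on $\{u=v\}$. Hence $|\{u\ne v\}|\ge A_u(t)$, and this proves optimality. ///

## 3. Level sets of Riesz transforms

In this section $0<s<n$ is given, $\gamma=n/s$, and $\Phi$ is defined in terms of $s$ as before. For a finite measure $\mu$ we write

$$D_\mu(t)=|\{x\in\mathbb R^n:\ |R^s\mu(x)|>t\}|.$$

**Theorem 2.** *Let $n\ge2$, and let $\mu$ be a finite positive Borel measure on $\mathbb R^n$, with total mass $M$ and with atoms of masses $m_j$.*

*a) If $0<s\le n-1$, then $t^\gamma D_\mu(t)$ is nonincreasing and tends to $\beta_nM^\gamma$ as $t\to0$. Moreover*

$$\beta_n\sum_jm_j^\gamma\le t^\gamma D_\mu(t)\le\beta_nM^\gamma,\qquad t>0.\tag{25}$$

*b) Suppose that $\mu$ is a finite sum of point masses, located at two or more distinct points. If $0<s\le n-1$, the upper bound in (25) is strict for every $t>0$. If $n-1<s<n$, it is false for all sufficiently small $t$.*

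Taking $n=2$ and $s=1$ we obtain the planar form of Boole's formula.

**Corollary 2.** *If $P$ is a polynomial of degree $N\ge1$ whose distinct zeros have multiplicities $m_j$, then*

$$\frac\pi{t^2}\sum_jm_j^2\le\Big|\Big\{z\in\mathbb C:\ \Big|\frac{P'(z)}{P(z)}\Big|>t\Big\}\Big|\le\frac{\pi N^2}{t^2},\qquad t>0.$$

*Equality holds on the right, for one or for all $t$, if and only if $P(z)=c(z-a)^N$.*

For measures of variable sign we lose at most a factor 2, in every dimension.

**Corollary 3.** *If $0<s\le n-1$ and $\nu$ is a finite real measure, whose positive and negative parts have masses $M_+$ and $M_-$, then*

$$t^\gamma D_\nu(t)\le\beta_n\Big(M_+^{\frac\gamma{\gamma+1}}+M_-^{\frac\gamma{\gamma+1}}\Big)^{\gamma+1}\le2\beta_n(M_++M_-)^\gamma.$$

**Proof of Theorem 2.** a) Let $p=1+(n-1)/s$, so that $p\ge2$. Assume first that $\mu$ has compact support, and put $u=\Phi*\mu$. Then $u$ satisfies (11), and $\nabla u=-R^s\mu$ a.e.

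The function $u$ is $p$-superharmonic by [CZ], [LM]; here is a short verification. Let $\varrho=(|x|^2+\epsilon^2)^{1/2}$ and $\Phi_\epsilon(x)=\Phi(\varrho)$. Then

$$D^2\Phi_\epsilon=\varrho^{-s-1}\big(-I+(s+1)\,\varrho^{-2}\,x\otimes x\big).$$

Since $p\ge2$ and $|x|\le\varrho$, for every unit vector $e$ we have

$$\Delta\Phi_\epsilon+(p-2)\,D^2\Phi_\epsilon\,e\cdot e\le\varrho^{-s-1}\big((p-1)s-(n-1)\big)=0.$$

For fixed $e$ this inequality is linear, so it passes to $\Phi_\epsilon*\mu$. Thus $\Phi_\epsilon*\mu$ is a smooth supersolution of the $p$-Laplace equation. These functions increase to $u$ as $\epsilon\downarrow0$, so $u$ is $p$-superharmonic.

By Theorem 1 a), $t^\gamma D_\mu(t)$ is nonincreasing. Since $|R^s\mu(x)|=(M+o(1))|x|^{-s}$ at infinity, its limit at $0$ is $\beta_nM^\gamma$. This proves the upper bound in (25) for compactly supported measures.

For a general $\mu$ let $\mu_k$ be its restriction to $B_k$. Then $R^s\mu_k\to R^s\mu$ a.e., and the upper bound follows from Fatou's lemma. As a consequence, if $\mu=\mu'+\mu''$ with $\mu',\mu''\ge0$, and $0<\lambda<1$, then for all $t>0$

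$$t^\gamma D_\mu(t)\le t^\gamma D_{\mu'}(\lambda t)+\beta_n\Big(\frac{\mu''(\mathbb R^n)}{1-\lambda}\Big)^\gamma.\tag{26}$$

The same inequality holds with $\mu$ and $\mu'$ interchanged. Take $\mu'=\mu_k$. If $a<b$, and $\lambda$ is so close to 1 that $a/\lambda<\lambda b$, we get, as $k\to\infty$,

$$(\lambda b)^\gamma D_\mu(b)\le(\lambda b)^\gamma D_{\mu_k}(\lambda b)+o(1)\le(a/\lambda)^\gamma D_{\mu_k}(a/\lambda)+o(1)\le(a/\lambda)^\gamma D_\mu(a)+o(1).$$

Letting $k\to\infty$ and then $\lambda\to1$ proves the monotonicity for $\mu$. The error term in (26) does not depend on $t$, so the value of the limit at $0$ also carries over from $\mu_k$ to $\mu$.

For the lower bound, fix finitely many atoms $a_1,\dots,a_J$. Let $\mu''$ be the restriction of $\mu$ to the union of the punctured balls $\{0<|x-a_j|<\delta\}$, where $\delta$ is so small that the balls are disjoint. Put $\mu'=\mu-\mu''$. Near $a_j$ we have $|R^s\mu'(x)|=m_j|x-a_j|^{-s}+O(1)$, and so

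$$\liminf_{t\to\infty}t^\gamma D_{\mu'}(t)\ge\beta_n\sum_{j\le J}m_j^\gamma.$$

The mass of $\mu''$ tends to $0$ with $\delta$. By (26), with $\mu$ and $\mu'$ interchanged, the same lower bound holds for $\liminf_{t\to\infty}t^\gamma D_\mu(t)$. By monotonicity it holds for $t^\gamma D_\mu(t)$ for every $t$, and $J$ is arbitrary.

b) We may assume that $M=1$ and $\int y\,d\mu(y)=0$. Set

$$\sigma=\int|y|^2d\mu(y)>0,\qquad Q(\theta)=\int\big((s+1)(y\cdot\theta)^2-|y|^2\big)\,d\mu(y),\quad|\theta|=1.$$

The mean of $Q$ over the unit sphere is $(s+1-n)\sigma/n$. Taylor's formula gives

$$\Phi*\mu(r\theta)=\Phi(r)+\tfrac12Q(\theta)r^{-s-1}+O(r^{-s-2})\qquad\text{as }r\to\infty,$$

and this expansion can be differentiated. Hence

$$|R^s\mu(r\theta)|=r^{-s}\Big(1+\frac{s+1}2\,Q(\theta)\,r^{-2}+O(r^{-3})\Big).$$

Let $t=R^{-s}$ with $R$ large. Outside a fixed ball, the set $\{|R^s\mu|>t\}$ is therefore squeezed between two regions of the form

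$$r<R\Big(1+\frac{s+1}{2s}\,Q(\theta)R^{-2}\pm CR^{-3}\Big).$$

Inside the fixed ball, the measure of $\{|R^s\mu|\le t\}$ tends to $0$ with $t$. This is because $R^s\mu$ is real analytic, and not identically zero, on the connected complement of the atoms. Integrating in polar coordinates,

$$D_\mu(R^{-s})=\beta_nR^n+\beta_n\frac{(s+1)(s+1-n)}{2s}\,\sigma R^{n-2}+o(R^{n-2}),\qquad R\to\infty.\tag{27}$$

If $s>n-1$, then (27) shows that the upper bound in (25) fails for small $t$. If $s<n-1$, it shows that the bound is strict for small $t$, and hence, by monotonicity, for all $t$.

Let $s=n-1$ and $n\ge3$. Then Theorem 1 c) applies to $u=\Phi*\mu$, with $p=2$ and $m=1$. Equality for some $t$ would force $u=\Phi(\cdot-x_0)$ near infinity. By analytic continuation $\mu=\delta_{x_0}$, contrary to our assumption.

Finally let $n=2$ and $s=1$, so that $|R^1\mu|=|f|$, where $f(z)=\sum_jm_j/(z-a_j)$. The function $1/f$ is univalent near infinity, and its inverse has an expansion

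$$z=\zeta+\sum_{k\ge0}b_k\zeta^{-k}.$$

For large $R$, the set $\{|f|>1/R\}$ lies inside the image of the circle $|\zeta|=R$. By Green's formula this curve encloses the area

$$\pi R^2-\pi\sum_{k\ge1}k|b_k|^2R^{-2k}.$$

This is less than $\pi R^2$ unless $f(z)=1/(z-b_0)$, which is excluded. Monotonicity again gives strict inequality for all $t$. ///

**Proofs of Corollaries 2, 3.** Corollary 2 is Theorem 2 for the measure that counts the zeros of $P$ with their multiplicities.

In Corollary 3 we may assume $M_\pm>0$. For $0<\lambda<1$,

$$t^\gamma D_\nu(t)\le t^\gamma D_{\nu^+}(\lambda t)+t^\gamma D_{\nu^-}\big((1-\lambda)t\big)\le\beta_n\Big[\Big(\frac{M_+}\lambda\Big)^\gamma+\Big(\frac{M_-}{1-\lambda}\Big)^\gamma\Big].$$

The choice $\lambda/(1-\lambda)=(M_+/M_-)^{\gamma/(\gamma+1)}$ gives the first inequality. The second follows from the concavity of $x\mapsto x^{\gamma/(\gamma+1)}$. ///

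**Remark.** Two constants are not determined by our results. For real measures and $n-2<s\le n-1$, the best $K$ in (3), with $M$ the total variation, lies in $[1,2]$, and we do not know whether it equals 1. For positive measures and $n-1<s<n$, Theorem 2 b) shows that the best $K$ is larger than 1, but does not give its value.
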